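# Arithmeticity and self-joinings of convex cocompact groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma<\operatorname{SO}^\circ(n,1)$, $n\ge3$, be a convex cocompact group with critical exponent $\delta>n-\frac32$. We show that along any sequence of inequivalent hyperspheres, the critical exponents of the stabilizers have upper limit at most $\delta-1$. This value is attained if and only if $\Gamma$ lies in an arithmetic lattice whose quotient contains a finite-volume geodesic hypersurface. The result extends the theorems of Margulis–Mohammadi and Bader–Fisher–Miller–Stover on hypersurfaces in closed manifolds to infinite volume. It needs no condition on the topology of the manifold, and the hypersurfaces need not be properly immersed. The main step is a superrigidity theorem for self-joinings of $\Gamma$ by arbitrary linear representations over local fields. As a further consequence, a Zariski dense self-joining of a Kleinian group with $\delta>\frac32$ has only finitely many orbits of admissible tori whose slices have dimension close to $\delta-1$.

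**Contents**

1. Introduction
2. Coding of the frame flow
3. Transverse entropy is zero or full
4. Limits of extremal sequences
5. Superrigidity of slice maps
6. Proofs of the main theorems
7. Extremal sequences in arithmetic groups

## 1. Introduction

This paper gives a geometric criterion for a convex cocompact group to be a subgroup of an arithmetic lattice. Our starting point is the work of Edwards, Lee and Oh [ELO], who count tori in packings made of finitely many orbits of a self-joining. Each such torus comes from a circle that stays round when the representation is changed. We ask how many such circles there can be, and what an abundance of them says about the group. We first recall what is known for geodesic hypersurfaces.

Throughout, $n\ge3$, $G=\operatorname{SO}^\circ(n,1)$, and $\Gamma<G$ is torsion-free, Zariski dense and convex cocompact. Its limit set is $\Lambda\subset\mathbb S=\partial\mathbb H^n$ and its critical exponent is $\delta$.

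### Geodesic hypersurfaces

**Theorem 1.1** ([MM], [BFMS], [Mi]). *Suppose that $\Gamma\backslash\mathbb H^n$ is closed, or that its convex core has totally geodesic boundary. If infinitely many properly immersed totally geodesic hypersurfaces meet the core, then $\Gamma$ is contained in an arithmetic lattice.*

The closed case is due to Margulis–Mohammadi for $n=3$ and, independently, to Bader–Fisher–Miller–Stover for all $n$. The case of geodesic boundary is a recent theorem of Miller, which answers a question of Oh. Miller also shows that the statement fails without the hypothesis on the boundary, even when $\delta\ge n-2$. Finite-volume submanifolds of the core are treated in [LO].

### An arithmeticity criterion

For general $\Gamma$ we measure the size of the hypersurfaces instead of only counting them. For a round sphere $S\subset\mathbb S$ of codimension one, called a *hypersphere*, let $\Gamma_S$ be the subgroup of $\Gamma$ preserving each side of $S$. Put
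$$\delta^\infty(\Gamma)=\inf\{s\ge0:\ \delta(\Gamma_S)>s\text{ for only finitely many $\Gamma$-orbits of hyperspheres }S\}.$$
Call $\Gamma$ *subarithmetic* if it lies in an arithmetic lattice $\Delta<G$ such that $\Delta\backslash\mathbb H^n$ contains a totally geodesic hypersurface of finite volume.

**Theorem 1.2.** *If $\delta>n-\frac32$, then $\delta^\infty(\Gamma)\le\delta-1$, and*
$$\delta^\infty(\Gamma)=\delta-1\iff\Gamma\text{ is subarithmetic}.$$

For a cocompact lattice we have $\delta=n-1$, and closed hypersurfaces have exponent $n-2$. So the closed case of Theorem 1.1 is included. For $n=3$ the theorem applies to every convex cocompact Kleinian group of dimension greater than $\frac32$, including Schottky and quasi-Fuchsian groups.

### Admissible tori

Let $n=3$, so that $G=\operatorname{PSL}_2(\mathbb C)$. Let $\rho=(\mathrm{id},\rho_2,\dots,\rho_d)$, $d\ge2$, be faithful convex cocompact representations with boundary maps $f_i$, and suppose that the self-joining $\Gamma_\rho=\rho(\Gamma)$ is Zariski dense in $G^d$. Following [ELO], a torus $(C_1,\dots,C_d)$ is *admissible* if each $\rho_i(\Gamma)C_i$ is locally finite and $f_i(C_1\cap\Lambda)=C_i\cap f_i(\Lambda)$.

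**Theorem 1.3.** *If $\delta>\frac32$, there is $\varepsilon>0$ such that only finitely many $\Gamma_\rho$-orbits of admissible tori satisfy $\dim(C_1\cap\Lambda)\ge\delta-1-\varepsilon$.*

By Marstrand's slicing theorem, $\delta-1$ is the generic dimension of a large circular slice of $\Lambda$. For rigid acylindrical groups, a finiteness statement for tori is deduced in [ELO] from the orbit closure theorem of [MMO].

Our method also gives the next result. Kim and Oh [KO1], [KO2] proved it when $\Lambda$ is doubly stable, for instance when $\mathbb S-\Lambda$ is disconnected.

**Theorem 1.4.** *Let $n=3$ and $\delta>1$. Let $\rho:\Gamma\to G$ be a Zariski dense representation with an equivariant embedding $f:\Lambda\to\mathbb S$. If $f$ maps $C\cap\Lambda$ into a circle for every circle $C$, then $f$ is the restriction of a Möbius transformation.*

### A superrigidity theorem for self-joinings

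A sequence of hyperspheres $S_j$ is *extremal* if the orbits $\Gamma S_j$ are distinct and $\liminf\delta(\Gamma_{S_j})\ge\delta-1$.

Let $V$ be a finite-dimensional vector space over a local field $\mathbf k$ of characteristic zero. For $\rho:\Gamma\to\operatorname{GL}(V)$, let $\Gamma_\rho=\{(\gamma,\rho(\gamma))\}$ be the self-joining. We call $\rho$ *independent* if $\mathbf k$ is non-archimedean, or if the real Zariski closure of $\Gamma_\rho$ contains $G\times\{1\}$. Thus $\rho$ fails to be independent exactly when $\operatorname{Ad}|_\Gamma$ factors through a real algebraic homomorphism defined on the Zariski closure of $\rho(\Gamma)$.

**Theorem 1.5.** *Let $\delta>n-\frac32$, let $(S_j)$ be extremal, and let $\rho$ be independent. If each $\rho(\Gamma_{S_j})$ fixes a point of $\mathbb P(V)$, then $\rho(\Gamma)$ preserves a probability measure on $\mathbb P(V)$.*

**Remark 1.6.**

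1. The superrigidity theorems of [BFMS] and [Mi] impose a compatibility condition on the target group. Theorem 1.5 needs none.
2. Our results do not contain those of [BFMS] and [Mi], which also treat higher codimension and, in [BFMS], cusps. For manifolds with geodesic boundary, [Mi] needs no hypothesis on exponents.
3. The bound $\delta>n-\frac32$ enters through Proposition 4.2, and we do not know the optimal threshold. Subarithmeticity implies $\delta^\infty\ge\delta-1$ whenever $\delta>1$.

**Example 1.7.** Cut a closed arithmetic 3-manifold along a non-separating embedded geodesic surface, and glue $r$ copies in a row. This is the core of an infinite-volume cover, and its exponent tends to $2$ as $r\to\infty$. For large $r$ the group has $\delta^\infty=\delta-1$. Up to conjugacy, all but countably many of its small quasiconformal deformations have $\delta^\infty<\delta-1$.

### On the proof of Theorem 1.2

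As in [MM], [BFMS] and [Mi], we lift measures on the hypersurfaces to a projective bundle and pass to a limit. Those works identify the limit using unipotent dynamics. Here the slices $S_j\cap\Lambda$ have no uniform thickness, so we use only the frame flow and entropy.

The entropy of the limit splits into a part along the hypersphere and a transverse part, in the spirit of [LY]. We show that, when the first part is positive, the transverse part is either zero or full. The argument compares forward and backward entropy, as in [MT], and uses local entropy averages [HS] and Hochman's inverse theorem [Ho]. Related growth of transverse dimension appears in [LM] and [BH], and the bound $\delta-1$ is analogous to the slicing theorems of [Sh] and [Wu].

Components of the limit with zero transverse entropy contribute at most $n-\frac52<\delta-1$. Extremality then forces the limit to be the Bowen–Margulis–Sullivan measure, and forces the projective fiber to carry no entropy. Superrigidity follows from a form of Ledrappier's invariance principle [Le], [AV] and a holonomy group modelled on Brin's [Br].

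### Organization

- Section 2 sets up a coding of the frame flow and its entropies.
- Section 3 proves the dichotomy for transverse entropy.
- Section 4 produces an equivariant map from an extremal sequence.
- Section 5 shows that such maps are constant for independent representations.
- Section 6 proves the main theorems.
- Section 7 constructs extremal sequences in subarithmetic groups.

## 2. Coding of the frame flow

### Notation

Logarithms and entropies are in base 2, and $d$ is the hyperbolic distance divided by $\ln2$. We write $[z]_m$ for the dyadic cube of side $2^{-m}$ containing $z$.

We use the hyperboloid model in $\mathbb R^{n,1}$, with form $\langle\cdot,\cdot\rangle$ and base point $o=e_{n+1}$. Identify $\mathbb S$ with the unit sphere of $\mathbb R^n$ and put $\hat\xi=(\xi,1)$. A vector $v$ in $\mathcal V=\{v:\langle v,v\rangle=1\}$ defines the hypersphere $S_v=\{\xi:\langle v,\hat\xi\rangle=0\}$, and $\Gamma_{S_v}$ is the stabilizer $\Gamma_v$. The space $T_\xi=\hat\xi^\perp/\mathbb R\hat\xi$ is Euclidean of dimension $n-1$, and $G$ maps these spaces to one another isometrically.

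Let $A=\{a_t\}$ translate with unit speed along the geodesic from $-e_n$ to $e_n$. Let $M\simeq\operatorname{SO}(n-1)$ fix this geodesic pointwise, and let $M_0<M$ fix $e_1$. Put $g^\pm=g(\pm e_n)$ and $v(g)=ge_1$. Then $G/AM_0$ is the space of *triples* $(\xi^-,\xi^+,v)$, where $\xi^-$ and $\xi^+$ are distinct points of $S_v$.

The set $\Omega=\{\Gamma g:g^\pm\in\Lambda\}$ is compact. We use three standard facts.

- The Patterson–Sullivan measure $\nu$ is Ahlfors $\delta$-regular [Su]. It vanishes on proper algebraic subvarieties of $\mathbb S$ ([FS], [ELO, §9]).
- The geodesic flow on $\Omega/M$ has topological entropy $\delta$. The Bowen–Margulis–Sullivan measure is its only invariant probability measure with this entropy [OP].
- The $M$-invariant lift $\mathsf m$ of this measure to $\Omega$ is mixing for $A$ [Wi].

"Almost every triple" refers to $\mathsf m$. So $\xi^\pm$ are independent and $\nu$-distributed, and $v$ is uniform on the unit sphere of $\{\hat\xi^-,\hat\xi^+\}^\perp$.

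### The coding

Let $\mu$ be an $A$-invariant probability measure on $\Omega$. Cover the convex core by finitely many small balls of generic radii, make them disjoint, and lift the pieces. This gives a Borel set $\mathcal D$, within a fixed distance of $o$, whose $\Gamma$-translates partition the convex hull of $\Lambda$. For $x\in\Omega$ let $\tilde x\in G$ be the lift with $\tilde xo\in\mathcal D$. Since the radii are generic,
$$\mu\{x:\text{the $r$-ball about $\tilde xo$ meets two translates of }\mathcal D\}=O(r).\tag{2.1}$$

Put $x_i=xa_i$, $v_i=v(\tilde x_i)$ and $\xi_i^\pm=\tilde x_i^\pm$. Define $\gamma_i\in\Gamma$ by $\tilde x_ia_1=\gamma_i\tilde x_{i+1}$. The $\gamma_i$ take finitely many values, and the $v_i$ are bounded. Write
$$\omega_{a,b}=(\gamma_a,\dots,\gamma_{b-1}),\qquad W_{a,b}=\gamma_a\cdots\gamma_{b-1}.$$
Then
$$W_{a,b}^{-1}v_a=v_b,\qquad W_{a,b}^{-1}\hat\xi_a^\pm=c^\pm\hat\xi_b^\pm\quad\text{with }c^\pm\asymp2^{\mp(b-a)}.\tag{2.2}$$
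The element $W_{0,m}$ determines $\xi_0^+$ up to $O(2^{-m})$. Conversely, $[\xi_0^+]_m$ determines $W_{0,m}$ up to $O(1)$ choices. The same holds for $\xi_m^-$.

For the stationary process $(\gamma_i,v_i)$ define
$$\begin{aligned}h&=H(\gamma_0\mid\omega_{-\infty,0})=H(\gamma_{-1}\mid\omega_{0,\infty}),\\ s^+&=H(\gamma_0\mid\omega_{-\infty,0},v_0)=\lim\tfrac1mH(\omega_{0,m}\mid v_0),\\ s^-&=H(\gamma_{-1}\mid\omega_{0,\infty},v_0)=\lim\tfrac1mH(\omega_{0,m}\mid v_m).\end{aligned}\tag{2.3}$$
The *transverse entropies* are $\alpha^\pm=h-s^\pm$. All these numbers are also defined for each ergodic component of the process, and they are the averages of their values on the components. Every statement below has a time-reversed version, which we use freely.

### Four lemmas

**Lemma 2.4.** *Let $X$ take finitely many values, let $\mathcal F$ be a $\sigma$-algebra, and let $Z_j\to Z$ in probability in a compact metric space. Then $\limsup H(X\mid\mathcal F,Z_j)\le H(X\mid\mathcal F,Z)$.*

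*Proof.* Choose a finite partition $\beta$ whose boundary is null for $Z$ and for which $H(X\mid\mathcal F,\beta(Z))\le H(X\mid\mathcal F,Z)+\varepsilon$. Then $\beta(Z_j)=\beta(Z)$ with probability tending to 1. Now apply Fano's inequality. ∎

**Lemma 2.5.** *For almost every ergodic component, $h\le\delta$. If moreover $s^+>0$, then the conditional law of $\xi_0^+$ given $v_0$ is almost surely non-atomic.*

*Proof.* Suppose we know $W_{0,m}$, and know $\tilde x_0o$ and $\tilde x_mo$ up to an error $r$. The last two data cost $O_r(1)$ entropy. By convexity we then know the intervening geodesic segment up to $O(r)$. By (2.1) we know each $\gamma_i$ with error probability $O(r)$. Fano's inequality gives $H(\omega_{0,m}\mid W_{0,m})=o(m)$.

On each component, $\frac1m(H(\omega_{0,m})-H(W_{0,m}))$ converges by subadditivity. By concavity the limit is 0 on almost every component. As $W_{0,m}$ takes $O(2^{\delta m})$ values, $h\le\delta$.

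The point $\xi_0^+$ is an atom of its conditional law exactly when it lies in a countable set depending measurably on $v_0$. Since $\Gamma$ is countable, this event is shift invariant, so it has probability 0 or 1. In the second case $H([\xi_0^+]_m\mid v_0)=o(m)$. Then $H(\omega_{0,m}\mid v_0)=o(m)$, so $s^+=0$. ∎

**Lemma 2.6** (Invariance principle). *Let $(Z_i)$ be jointly stationary with $(\gamma_i)$, with values in a compact metric space of finite box dimension. Suppose that $Z_0=\Phi_i(Z_i)$ for $i\ge0$, where the $\Phi_i$ are bijections determined by $\omega_{0,\infty}$ and $\frac1i\log^+\operatorname{Lip}(\Phi_i)\to0$ in probability. Then $\omega_{-\infty,0}$ and $Z_0$ are conditionally independent given $\omega_{0,\infty}$.*

*Proof.* Let $\beta$ be a partition of mesh $2^{-\varepsilon m}$ with $\log|\beta|=O(\varepsilon m)$. By the chain rule and stationarity,
$$mh-O(\varepsilon m)\le H(\omega_{-m,0}\mid\omega_{0,\infty},\beta(Z_0))=\sum_{i=0}^{m-1}H(\gamma_{-1}\mid\omega_{0,\infty},\beta(Z_i)).$$
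The pair $(\omega_{0,\infty},\beta(Z_i))$ determines $Z_0$ with an error tending to 0 in probability as $m\to\infty$, uniformly in $i<m$. By Lemma 2.4 each summand is at most $H(\gamma_{-1}\mid\omega_{0,\infty},Z_0)+o(1)$. Letting $\varepsilon\to0$, this entropy equals $h$. The chain rule now gives $H(\omega_{-m,0}\mid\omega_{0,\infty},Z_0)=mh$ for all $m$. ∎

**Lemma 2.7.** *Let $\mu=\mathsf m$, and let $\phi,z$ be measurable $\Gamma$-equivariant maps on triples. If $\phi(\tilde x)$ is almost surely a function of $(\omega_{-\infty,0},z(\tilde x))$, then $\phi$ is almost everywhere a function of $(\xi^-,z)$.*

*Proof.* Call a frame good if the functional relation holds at all its integer times and if, for all large $i$, the $2^{-i/2}$-ball about its base point at time $-i$ meets only one translate of $\mathcal D$. By (2.1) and Borel–Cantelli, almost every frame is good.

Take two triples with the same $\xi^-$ and the same $z$, over which almost all frames are good. Choose good frames over them based on a common horosphere about $\xi^-$. At time $-i$ their base points are $O(2^{-i})$ apart, so for all large $i$ they lie in the same translate of $\mathcal D$. At such a time the two frames have the same past word and the same value of $z$, hence the same value of $\phi$. Equivariance concludes the proof. ∎

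## 3. Transverse entropy is zero or full

In this section we fix an ergodic component satisfying Lemma 2.5 in both time directions. Its law is denoted by $\mathbf P$.

**Theorem 3.1.** *We have $s^+=s^-$. Moreover, either $\alpha^\pm=0$ or $s^\pm\le\max(h-1,0)$.*

**Proposition 3.2.** *If $s^+>0$, then $\alpha^-\le\alpha^+$. If equality holds, then $\alpha^+\notin(0,1)$.*

The proposition implies the theorem. Indeed, if $s^+>0$ then $s^-\ge s^+>0$. The time-reversed proposition gives $s^+=s^-$, and hence $\alpha^\pm=0$ or $\alpha^\pm\ge1$. By symmetry, the only other case is $s^+=s^-=0$.

We need the following special case of Hochman's inverse theorem.

**Theorem 3.3** ([Ho, Thm. 2.7]). *Given $\varepsilon>0$ and $l\ge2$, there is $\eta>0$ such that the following holds for all large $k$. Let $X$ have law $\theta$ on $2^{-k}\mathbb Z\cap[0,1)$, with $H(\theta*\theta)<H(\theta)+\eta k$. Then for all but $2\varepsilon k$ levels $0\le j\le k-l$, the entropy $H([X]_{j+l}\mid[X]_j)$ is either at most $2\varepsilon l$ or at least $(1-2\varepsilon)l$.*

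### Tangent hyperspheres

Write $\alpha=\alpha^-$. We may assume $\alpha>0$. Let $u_i$ be the class of $v_i$ in $T_{\xi_i^+}$, and let $\mathcal F_i$ be generated by $\omega_{i,\infty}$ and $u_i$. Lemma 2.6, applied to the $u_i$, gives $H(\gamma_{-1}\mid\mathcal F_0)=h$.

Given $\mathcal F_{-j}$, the vector $v_{-j}$ lies on a known line parallel to $\hat\xi_{-j}^+$. By (2.2), the map $v_{-j}\mapsto v_0$ contracts this line by a factor $\asymp2^{-j}$. So $v_0$ lies in a known segment of length $O(2^{-j})$ parallel to $\hat\xi_0^+$.

**Lemma 3.4.** *Let $\varepsilon>0$. For all large $l$ and all $j\ge0$, an $\mathcal F_{-j}$-measurable family of at most $2^{(\alpha-\varepsilon)l}$ cubes contains $[v_0]_{j+l}$ with probability at most $\varepsilon$.*

*Proof.* Given $\mathcal F_{-j}$, a cube of level $j+l$ for $v_0$ confines $v_{-j}$ to $O(1)$ cubes of level $l$. By stationarity we may take $j=0$ and a family of at most $2^{(\alpha-\varepsilon/2)l}$ cubes.

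Put $\omega=\omega_{-l,0}$. By the chain rule and Birkhoff's theorem, we have in probability
$$-\tfrac1l\log\mathbf P(\omega\mid\mathcal F_0)\to h,\qquad-\tfrac1l\log\mathbf P(\omega\mid\mathcal F_0,v_0)\to s^-.$$
Let $I=-\frac1l\log\mathbf P(\omega\mid\mathcal F_0,[v_0]_l)$. The ratio $\mathbf P(\omega\mid\mathcal F_0,[v_0]_l)/\mathbf P(\omega\mid\mathcal F_0,v_0)$ has mean at most 1, so $I\ge s^--o(1)$ in probability. On the other hand,
$$\mathbf EI=\frac1l\sum_{i<l}H(\gamma_{-i-1}\mid\mathcal F_{-i},[v_0]_l)\le s^-+o(1).$$
This follows from Lemma 2.4, because $\mathcal F_{-i}$ and $[v_0]_l$ determine $v_{-i}$ up to $O(2^{i-l})$. Hence $I\to s^-$ in probability.

So with probability $1-o(1)$, the word $\omega$ lies in a list of at most $2^{(s^-+\varepsilon/4)l}$ words determined by $\mathcal F_0$ and $[v_0]_l$. The union of these lists over our family of cubes is $\mathcal F_0$-measurable and has at most $2^{(h-\varepsilon/4)l}$ elements. By the first limit above, it contains $\omega$ with probability $o(1)$, uniformly in the family. ∎

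### Proof of Proposition 3.2

Let $k$ be large, and let $\zeta\in\mathbb S$ be a representative of the cell $[\xi_0^+]_k$, fixed in advance for each cell. For $m\ge k$ put $D=[v_0]_m$. Let $c$ and $c'$ be the lower corners of $D$ and $[v_0]_{m+k}$, and put $Z=2^m(c'-c)$.

Let $\eta_D$ be the law of $Z$ given $D$. Let $\mathbf P^*$ be the law of $(D,\zeta,Z)$ modified so that $\zeta$ and $Z$ are conditionally independent given $D$. Let $t_\zeta(Z)$ be the level-$k$ cube containing the Euclidean projection of $Z$ along $\hat\zeta$. Set
$$e(D,\zeta)=H_{\eta_D}\big([\langle Z,\hat\zeta\rangle]_k\big),\qquad f(D,\zeta)=H_{\eta_D}\big(Z\mid t_\zeta(Z)\big).$$

**Step 1: projections are small.** Since $\langle v_0,\hat\xi_0^+\rangle=0$, we have
$$\langle Z,\hat\zeta\rangle=-2^m\langle c,\hat\xi_0^+\rangle+O(2^{-k}).$$
For $N\ge m+k$, this number is determined up to $O(2^{-k})$ by $D$ and $\omega_{0,N}$. Hence
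$$H\big([\langle Z,\hat\zeta\rangle]_k\mid D,\zeta\big)\le I\big([v_0]_{m+k};\omega_{0,N}\mid[v_0]_m,\zeta\big)+O(1).$$
By the chain rule, the mutual informations for $m=k,2k,\dots$ with $m+k\le N$ sum to at most $I(v_0;\omega_{0,N})+H(\zeta)=\alpha^+N+o(N)$. So the left side is at most $\alpha^+k+O(1)$ for arbitrarily large $m$.

For fixed $k$ we also have $I(\zeta;Z\mid D)=H(\zeta\mid[v_0]_m)-H(\zeta\mid[v_0]_{m+k})\to0$ as $m\to\infty$. By Pinsker's inequality we can choose $m=m(k)\ge k$ such that $\mathbf P$ and $\mathbf P^*$ differ by at most $1/k$ in total variation, and
$$\mathbf E^*e(D,\zeta)\le\alpha^+k+O(1).\tag{3.5}$$

**Step 2: fibers are large at every scale.** Given $\varepsilon$ and $l$, call a level $0\le j\le k-l$ *heavy* for $(D,\zeta,Z)$ if
$$\eta_D\big([Z]_{j+l}\mid[Z]_j,t_\zeta(Z)\big)>2^{-(\alpha-2\varepsilon)l}.$$
Given $\mathcal F_{-m-j}$, the point $\zeta$ is known, and $v_0$ lies in a known segment of length $O(2^{-m-j})$ with direction $\hat\zeta+O(2^{-k})$. So $(D,[Z]_j,t_\zeta(Z))$ has $O(1)$ possible values. For each value, at most $2^{(\alpha-2\varepsilon)l}$ cubes make $j$ heavy. For $l$ large in terms of $\varepsilon$, Lemma 3.4 gives
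$$\mathbf P^*(j\text{ is heavy})\le\varepsilon+1/k.\tag{3.6}$$
Taking $l=k$ and $j=0$, we get $f(D,\zeta)\ge\alpha k-o(k)$ in probability as $k\to\infty$.

**Step 3: the inequality.** Let $\zeta,\zeta'$ be conditionally independent copies given $D$. As $k\to\infty$, their joint law tends to that of two conditionally independent copies of $\xi_0^+$ given $v_0$. By Lemma 2.5, the limit gives no mass to the diagonal.

We have $\langle\hat\zeta,\hat\zeta'\rangle=-\frac12|\zeta-\zeta'|^2$. So if $|\zeta-\zeta'|\ge\kappa$, then $t_\zeta(Z)$ and $[\langle Z,\hat\zeta'\rangle]_k$ determine $Z$ up to $O_\kappa(1)$ choices. In that case $e(D,\zeta')\ge f(D,\zeta)-O_\kappa(1)$. Therefore $e(D,\zeta)\ge\alpha k-o(k)$ in probability, and (3.5) gives $\alpha\le\alpha^+$.

**Step 4: equality gives small doubling.** Suppose that $\alpha=\alpha^+\in(0,1)$. Then $e(D,\zeta)/k\to\alpha$ in probability.

Fix $\kappa>0$ such that, for large $k$, three conditionally independent copies of $\zeta$ are $\kappa$-separated with probability at least $\frac12$. Fix $\varepsilon$ small in terms of $\alpha$, and then $l$ large in terms of $\varepsilon$ and $\kappa$. By (3.6) and Markov's inequality, for large $k$ there are a cube $D$ and $\kappa$-separated points $\zeta_1,\zeta_2,\zeta_3$ with these properties:

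- $e(D,\zeta_i)\le\alpha k+o(k)$ and $f(D,\zeta_i)\ge\alpha k-o(k)$ for each $i$;
- the $\eta_D$-expected number of heavy levels for $\zeta_1$ is at most $8\varepsilon k$.

From now on $Z$ has law $\eta_D$. Choose multiples $n_i$ of $\hat\zeta_i$ such that the three products $\langle n_i,n_{i'}\rangle$, $i\ne i'$, are equal. Write $Z=Z_1n_1+Z_2n_2+Z_3n_3+Z_4$, with $Z_4$ orthogonal to all $n_i$. After a common rescaling of the $n_i$ and a translation, we may assume $Z_1,Z_2\in[0,1)$. These coordinates are $O_\kappa(1)$-bi-Lipschitz.

Let $X_1,X_2$ be $Z_1,Z_2$ rounded down to $2^{-k}\mathbb Z$, and put $R=[(Z_3,Z_4)]_k$. The three projections $\langle Z,n_i\rangle$ are proportional to $Z_2+Z_3$, $Z_1+Z_3$ and $Z_1+Z_2$. The variables $(X_2,R)$ and $t_{\zeta_1}(Z)$ determine each other up to $O_\kappa(1)$ choices, and so do $(X_1,R)$ and $t_{\zeta_2}(Z)$. So up to $o(k)$,
$$H(X_1\mid R),\ H(X_2\mid R),\ H(X_1+X_2\mid R)\le\alpha k\le H(X_1\mid X_2,R),\ H(X_2\mid X_1,R).$$

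We now use the entropy form of the Balog–Szemerédi–Gowers argument (cf. [Ta]). Let $X_1'$ be a conditionally independent copy of $X_1$ given $(X_2,R)$, and put $\Sigma=X_1+X_1'+X_2$. Each of the pairs $(X_1,X_1'+X_2)$ and $(X_1',X_1+X_2)$ determines $\Sigma$, and together they determine $(X_1,X_1',X_2)$. By submodularity,
$$H(X_1,X_1',X_2\mid R)+H(\Sigma\mid R)\le4\alpha k+o(k).$$
The first term equals $H(X_2\mid R)+2H(X_1\mid X_2,R)$, which is at least $3\alpha k-o(k)$. Hence
$$H(X_1+X_1'\mid X_2,R)\le H(\Sigma\mid R)\le\alpha k+o(k).$$
If $\theta$ is the conditional law of $X_1$ given $(X_2,R)$, this says that
$$\mathbf E\big[H(\theta*\theta)-H(\theta)\big]=o(k),\qquad\mathbf EH(\theta)\le\alpha k+o(k).$$

**Step 5: the contradiction.** Since $H(\theta*\theta)\ge H(\theta)$, Theorem 3.3 applies to $\theta$ with probability $1-o(1)$. Call $j$ *low* if $H_\theta([X_1]_{j+l}\mid[X_1]_j)\le2\varepsilon l$. The sum of these entropies over all $j$ is at most $lH(\theta)$. So the expected number of low levels is at least
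$$\Big(1-2\varepsilon-\frac{\alpha}{1-2\varepsilon}\Big)k-o(k)\ge\frac{(1-\alpha)k}2.$$

At a low level, Markov's inequality gives $\theta([X_1]_{j+l}\mid[X_1]_j)\ge2^{-4\varepsilon l}$ with $\theta$-probability at least $\frac12$. When this happens, $[X_1]_{j+l}$ lies in a list of at most $2^{4\varepsilon l}$ intervals determined by $([X_1]_j,X_2,R)$. Then $[Z]_{j+l}$ lies in a list of $O_\kappa(2^{4\varepsilon l})$ cubes determined by $([Z]_j,t_{\zeta_1}(Z))$.

The probability that $[Z]_{j+l}$ lies in this list while $j$ is not heavy is $O_\kappa(2^{(6\varepsilon-\alpha)l})\le\varepsilon$. Summing over $j$ gives $(1-\alpha)k/4\le9\varepsilon k$. This is false for small $\varepsilon$. ∎

## 4. Limits of extremal sequences

**Definition 4.1.** A *slice map* for $\rho:\Gamma\to\operatorname{GL}(V)$ is a measurable equivariant map $\lambda$ from triples to probability measures on $\mathbb P(V)$ which agrees almost everywhere with a function of $(\xi^-,v)$, and also with a function of $(\xi^+,v)$.

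**Proposition 4.2.** *Let $\delta>n-\frac32$ and let $(S_j)$ be extremal. Then $\delta(\Gamma_{S_j})\to\delta-1$. If each $\rho(\Gamma_{S_j})$ fixes a point $y_j\in\mathbb P(V)$, then $\rho$ has a slice map.*

The following lemma prevents the limit from concentrating on hypersurfaces. It says that following two hyperspheres at once costs entropy in one of the two time directions.

**Lemma 4.3.** *Let $x$ be any random point of $\Omega$, and let $v_0'\ne\pm v_0$ be a random vector in $\mathcal V$. Put $W=W_{0,m}$ and $v_m'=W^{-1}v_0'$. Then*
$$H(W\mid v_0,v_0')+H(W\mid v_m,v_m')\le(2n-5)m+O(\log m).$$

*Proof.* For $i=0,m$, let $z_i\ne0$ be the component of $v_i'$ orthogonal to $v_i$, and put $b_i^\pm=|\langle z_i,\hat\xi_i^\pm\rangle|$. By (2.2), $b_m^\pm\asymp2^{\pm m}b_0^\pm$. Let $t$ be the largest integer in $[0,m]$ with $4^tb_0^+\le b_0^-$, or $0$ if there is none. Then, with Euclidean norms,
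$$b_0^+\ll4^{-t}|z_0|,\qquad b_m^-\ll4^{-(m-t)}|z_m|.$$

A bounded element of $G$ takes $S_{v_0}$ to the unit sphere $\mathbb S^{n-2}$. Up to a bounded factor, $\langle z_0,\hat\xi\rangle/|z_0|$ becomes an affine function with coefficients of norm 1. The subset of $\mathbb S^{n-2}$ where such a function is $O(r^2)$ lies within $O(r)$ of a round subsphere of codimension one, possibly reduced to a point.

So, given $(v_0,v_0',t)$, the point $\xi_0^+$ lies in $O(2^{(n-3)t})$ balls of radius $2^{-t}$ in $S_{v_0}$. Hence $W$ has $O(2^{(n-2)m-t})$ possible values. In the same way, given $(v_m,v_m',t)$, it has $O(2^{(n-2)m-(m-t)})$ possible values. Add the two bounds and use $H(t)\le\log(m+1)$. ∎

### Proof of Proposition 4.2

Write $S_j=S_{w_j}$ and $\Gamma_j=\Gamma_{w_j}$. Passing to a subsequence, assume $\delta(\Gamma_j)\to s\ge\delta-1$. We must show that $s=\delta-1$, for which we may take $\rho$ trivial, and construct $\lambda$.

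**Step 1: the limit measure.** We adapt Misiurewicz's proof of the variational principle. For arbitrarily large $N=N_j$ there is a set $B_j\subset\Gamma_j$ with $\log|B_j|\ge N(\delta(\Gamma_j)-1/j)$ and $|d(o,\gamma o)-N|\le1$ for all $\gamma\in B_j$.

Fix two limit points $\zeta_1,\zeta_2$ of $\Gamma_j$. For $\gamma\in B_j$, one of the four geodesics from $\zeta_a$ to $\gamma\zeta_b$ passes within $O_j(1)$ of both $o$ and $\gamma o$. So there is a frame $g_\gamma$ with $g_\gamma^\pm\in\Lambda$ and $v(g_\gamma)=w_j$ such that $d(g_\gamma o,o)$ and $d(g_\gamma a_No,\gamma o)$ are $O_j(1)$. We take $N_j\ge j$ so large that all terms $O_j(1)$ below are at most $N_j/j$.

Let $\hat\mu_j$ be the law of $\Gamma(g_\gamma m_0a_t,y_j)$ in $\Gamma\backslash(G\times\mathbb P(V))$, where $\gamma\in B_j$, $m_0\in M_0$ and $t\in[0,N_j]$ are uniform. Along a subsequence, $\hat\mu_j$ converges to an $AM_0$-invariant probability measure $\hat\mu$. Let $\mu$ be its projection to $\Omega$, and use the coding of Section 2 for $\mu$. Let $Y_i\in\mathbb P(V)$ be the fiber coordinate over $\tilde x_i$, and let $H_j$ denote entropy under $\hat\mu_j$.

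Now take $t$ uniform in $[0,1]$ instead. Then $W_{0,N}$ determines $\gamma$ up to $O_j(1)$ choices. Since $\gamma$ fixes $w_j$ and $y_j$, both $(v_0,Y_0)$ and $(v_N,Y_N)$ take $O_j(1)$ values. Split $W_{0,N}$ into blocks of length $m$, average over the $m$ possible offsets, and use concavity:
$$\begin{aligned}\log|B_j|-O_j(1)\le H(W_{0,N}\mid v_0,Y_0)&\le\frac1m\sum_{i<N}H(W_{i,i+m}\mid v_i,Y_i)+O(m)\\&\le\frac NmH_j(W_{0,m}\mid v_0,Y_0)+O(m).\end{aligned}$$
The same argument works in reverse time. So for every $m$,
$$\liminf_jH_j(W_{0,m}\mid v_0,Y_0)\ge sm,\qquad\liminf_jH_j(W_{0,m}\mid v_m,Y_m)\ge sm.\tag{4.4}$$

Fix $m$, and write $\omega=\omega_{0,m}$ and $W=W_{0,m}$. By Skorokhod's theorem, realize $\hat\mu_j$ and $\hat\mu$ by random points that converge almost surely. Variables with law $\hat\mu_j$ carry a superscript $j$. By (2.1), almost surely $\omega^j=\omega$ for large $j$, and $(v_0^j,Y_0^j)\to(v_0,Y_0)$. Lemma 2.4 and (4.4) give $H(\omega\mid v_0,Y_0)\ge sm$, and similarly in reverse time. Letting $m\to\infty$,
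$$H(\gamma_0\mid\omega_{-\infty,0},v_0,Y_0)\ge s,\qquad H(\gamma_{-1}\mid\omega_{0,\infty},v_0,Y_0)\ge s.\tag{4.5}$$

**Step 2: the limit is $\mathsf m$.** Let $\mathcal E$ be the event that the ergodic component of $(\gamma_i,v_i)$ has $\alpha^\pm=0$, and put $p=\mu(\mathcal E)$. Let $\bar s$ be the average of $s^+=s^-$ over the other components. By Theorem 3.1 and Lemma 2.5, $\bar s\le\delta-1$.

Up to one bit, we may condition on $\mathcal E$ or its complement when estimating $H(W\mid v_0^j)+H(W\mid v_m^j)$. On the complement, Lemma 2.4 bounds the upper limit in $j$ by $2\bar sm+o(m)$.

Now condition on $\mathcal E$. Let $v_0'$ be a copy of $v_0$, conditionally independent of everything else given $\omega$, and put $v_m'=W^{-1}v_0'$. For $i=0,m$,
$$H(W\mid v_i^j)\le H(W\mid v_i^j,v_i')+I(\omega;v_i'\mid v_i^j)\le H(W\mid v_i^j,v_i')+I(\omega;v_i).$$
The last term is $o(m)$ because $\alpha^\pm=0$. The law of $v_0'$ does not depend on $j$, while $v_0^j\in\Gamma w_j$ and the sets $\pm\Gamma w_j$ are disjoint. So $v_0'\ne\pm v_0^j$ with probability tending to 1. Lemma 4.3 then bounds the upper limit in $j$ by $(2n-5)m+o(m)$.

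Comparing with (4.4) and letting $m\to\infty$, we obtain
$$s\le p\big(n-\tfrac52\big)+(1-p)\bar s.$$
Since $n-\frac52<\delta-1\le s$, this forces $p=0$ and $s=\bar s=\delta-1$. By Theorem 3.1, almost every component has $s^\pm=\delta-1$ and $h=\delta$.

The $\gamma_i$ are functions on $\Omega/M$. So $\mu$ projects to the measure of maximal entropy, and the average of the $M$-translates of $\mu$ is $\mathsf m$. As $\mathsf m$ is ergodic, $\mu=\mathsf m$.

**Step 3: the slice map.** Disintegrate $\hat\mu$ over $\mathsf m$. By $AM_0$-invariance, this gives an equivariant map $\lambda$ on triples. The measure $\lambda(\tilde x)$ is the law of $Y_0$ given $\omega_{-\infty,\infty}$ and $v_0$.

Since $s^+=s$, the first inequality in (4.5) shows that conditioning on $Y_0$ does not reduce $H(\gamma_0\mid\omega_{-\infty,0},v_0)$. By the chain rule, $\omega_{0,\infty}$ and $Y_0$ are conditionally independent given $(\omega_{-\infty,0},v_0)$. So $\lambda(\tilde x)$ is a function of $(\omega_{-\infty,0},v_0)$. By Lemma 2.7, $\lambda$ is a function of $(\xi^-,v)$. Reversing time completes the proof. ∎

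## 5. Superrigidity of slice maps

In this section we assume only that $\delta>1$, and we use the coding for $\mu=\mathsf m$.

**Theorem 5.1.** *If $\rho$ is independent, then every slice map for $\rho$ is almost everywhere constant.*

**Lemma 5.2.** *A measurable function $\phi(\xi^-,\xi^+)$ that agrees almost everywhere with a function of $(\xi^-,v)$ is almost everywhere a function of $\xi^-$. In particular, a slice map that does not depend on $v$ is constant.*

*Proof.* Send a typical $\xi^-$ to $\infty$, so that the hyperspheres through it become affine hyperplanes of $\mathbb R^{n-1}$. For almost every unit vector $u$, the function $\phi(\xi^-,\xi)$ is $\nu$-almost everywhere a function of $u\cdot\xi$.

Suppose it is not constant. Then there are nonzero restrictions $\nu_1,\nu_2$ of $\nu$ to compact sets whose projections under $\xi\mapsto u\cdot\xi$ are mutually singular for almost every $u$. Since $\delta>1$, the measures $\nu_i$ have finite 1-energy. So almost all their projections have densities $p_{i,u}\in L^2$ [Ma, Thm. 9.7]. Plancherel's theorem gives
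$$\int\langle p_{1,u},p_{2,u}\rangle_{L^2}\,du=c\iint\frac{d\nu_1(\xi)\,d\nu_2(\eta)}{|\xi-\eta|}>0,$$
a contradiction. ∎

### Proof of Theorem 5.1

By Lemma 5.2, it suffices to show that the slice map $\lambda$ does not depend on $v$.

**Step 1: Oseledets spaces.** The map $\lambda$ defines an $A$-invariant measure on the projective bundle over $\mathsf m$. Apply Oseledets' theorem, which holds over local fields [Ra], to the cocycle $\rho(W_{0,m})^{-1}$. It gives a splitting $V=\bigoplus E_i$.

The forward Lyapunov flag is defined by growth rates along the ray to $\xi^+$. So it is an equivariant function $F^+(\xi^+)$. Likewise the backward flag is $F^-(\xi^-)$. Each $E_i$ is an intersection of members of these flags, and it maps isomorphically onto a graded piece $Q^\pm(\xi^\pm)$ of each.

By Poincaré recurrence, $\lambda$ is carried by $\bigcup\mathbb P(E_i)$. By ergodicity, the mass of each $\mathbb P(E_i)$ is constant. Fix $i$ for which this mass is positive, and let $\lambda'$ be the normalized restriction of $\lambda$ to $\mathbb P(E_i)$.

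On $Q^+$ the cocycle has a single exponent, so its projective Lipschitz constants grow subexponentially. Choose a random point of $\mathbb P(E_i)$ with conditional law $\lambda'$, and let $\bar Y_0$ be its image in $\mathbb P(Q^+(\xi_0^+))$. After measurable isometric trivializations, Lemma 2.6 applies to $(u_0,\bar Y_0)$, where $u_0$ is the class of $v_0$ in $T_{\xi_0^+}$. It shows that the image of $\lambda'(\tilde x)$ in $\mathbb P(Q^+)$ is a function of $(\omega_{0,\infty},u_0)$.

By Lemma 2.7, and the same argument in reverse time, the image of $\lambda'(\xi^-,\xi^+,v)$ in $\mathbb P(Q^\pm(\xi^\pm))$ has the form $\Phi^\pm_{\xi^\pm}(u^\pm)$. Here $u^\pm$ is the class of $v$ in $T_{\xi^\pm}$. Define probability measures
$$\Theta_\xi^\pm=\int\delta_u\otimes\Phi_\xi^\pm(u)\,du,$$
where $u$ runs over the unit sphere of $T_\xi$.

**Step 2: holonomy.** For almost every $(\xi^-,\xi^+)=(\eta,\xi)$ there are isomorphisms
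$$T_\eta\leftarrow\{\hat\xi,\hat\eta\}^\perp\to T_\xi,\qquad Q^-(\eta)\leftarrow E_i\to Q^+(\xi).$$
Together they give a map $\tau_{\xi\eta}$ that carries $\Theta_\eta^-$ to $\Theta_\xi^+$.

Fix a typical pair $(\eta_*,\xi_*)$, and put $T=T_{\xi_*}$ and $Q=Q^+(\xi_*)$. Let $\mathcal H<\operatorname O(T)\times\operatorname{PGL}(Q)$ be the stabilizer of $\Theta_{\xi_*}^+$. It is a closed subgroup. For almost every $(\xi,\eta)$,
$$\tau_{\xi_*\eta}\,\tau_{\xi\eta}^{-1}\,\tau_{\xi\eta_*}\,\tau_{\xi_*\eta_*}^{-1}=\big(p(\xi,\eta),\,q(F^+(\xi),F^-(\eta))\big)\in\mathcal H.\tag{5.3}$$
Here $p$ and $q$ are rational maps of their arguments.

To compute $p$, send $\xi_*$ to $\infty$ and identify each $T_\xi$ with $\mathbb R^{n-1}$. The normals of a sphere at two of its points $\xi,\eta$ differ by the reflection $r_{\xi-\eta}$ in $(\xi-\eta)^\perp$. So
$$p(\xi,\eta)=r_{\xi-\eta}\,r_{\xi-\eta_*}.$$
Thus the values of $p$ include the identity and generate $\operatorname{SO}(T)$.

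We claim that $\mathcal H\supset\operatorname{SO}(T)\times\{1\}$. This makes $\Phi_{\xi_*}^+$ constant, so $\lambda'$ does not depend on $v$, and the theorem follows.

**Step 3: archimedean fields.** The stabilizer of a probability measure on a real projective space is real algebraic [Zi, Thm. 3.2.4]. The product of the unit sphere of $T$ with $\mathbb P(Q)$ embeds equivariantly in a real projective space. So $\mathcal H$ is real algebraic.

Let $\mathcal Z^\pm$ be the smallest real Zariski closed set containing $(\xi,F^\pm(\xi))$ for almost every $\xi$. It is $\Gamma_\rho$-invariant, and hence $G\times\{1\}$-invariant by independence. So $\mathcal Z^\pm=\mathbb S\times\mathcal Q^\pm$ for some sets of flags $\mathcal Q^\pm$.

By Fubini's theorem, an algebraic condition that holds for almost every pair holds on all of $\mathcal Z^+\times\mathcal Z^-$, wherever it is defined. In (5.3) we may therefore fix the two flags and let $\xi$ and $\eta$ vary freely. Taking quotients of the resulting elements of $\mathcal H$ proves the claim.

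**Step 4: non-archimedean fields.** Let $K<\operatorname{PGL}(Q)$ be a compact open subgroup. The compact group $\mathcal H'=\mathcal H\cap(\operatorname O(T)\times K)$ has countable index in $\mathcal H$. Its projection $J$ to $\operatorname O(T)$ is closed, and hence algebraic.

By (5.3), $p(\xi,\eta)$ lies in a single coset of $J$ on a set of positive measure. Since $\nu\times\nu$ vanishes on proper subvarieties, all values of $p$ lie in this coset. Hence $J\supset\operatorname{SO}(T)$.

The identity component of the compact group $\mathcal H'$ then maps onto $\operatorname{SO}(T)$. It lies in $\operatorname O(T)\times\{1\}$, because $K$ is totally disconnected. This proves the claim. ∎

### A complement in dimension three

For $n=3$, let $\iota:\Gamma\to\operatorname{SL}_2(\mathbb C)$ be a lift of the inclusion. It exists because $\Gamma$ is discrete and torsion-free.

**Lemma 5.4.** *If $\rho_1:\Gamma\to\operatorname{SL}_2(\mathbb C)$ is independent, then neither $\rho_1\otimes\iota$ nor $\rho_1\otimes\bar\iota$ has a slice map.*

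*Proof.* By complex conjugation it suffices to treat $\rho_1\otimes\iota$. Suppose that $\lambda$ is a slice map. Regard points of $\mathbb S$ as lines in $\mathbb C^2$. Then $\iota$ has exponents $\pm\frac12$ and Oseledets lines $\xi^\pm$. Let $\pm\chi$ be the exponents of $\rho_1$.

If $\chi\ne\frac12$, each Oseledets space of $\rho_1\otimes\iota$ lies in $\mathbb C^2\otimes\xi^+$ or in $\mathbb C^2\otimes\xi^-$.

If $\chi=\frac12$, the only exception is the space of exponent zero. It is the sum of the lines $f^+\otimes\xi^-$ and $f^-\otimes\xi^+$, where $f^\pm=f^\pm(\xi^\pm)$ are the Oseledets lines of $\rho_1$. Suppose that $\lambda$ gives it positive mass, and apply Steps 1 and 2, which do not use independence. The holonomy $q$ preserves the two corresponding lines in $Q$ and acts on them by $(c_f/c_\xi)^{\pm1}$. Here $c_\xi$ is a cross-ratio of $\xi_*,\xi,\eta_*,\eta$, and $c_f$ is the same cross-ratio of their images under $f^\pm$.

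The algebraic condition $|c_f|=|c_\xi|$ cannot hold almost everywhere. Indeed, as in Step 3, the independence of $\rho_1$ would let us vary $c_\xi$ while keeping $c_f$ fixed. So some element of $\mathcal H$ acts on $\mathbb P(Q)$ as a loxodromic map fixing the two lines. Hence $\lambda'$ is carried by these lines.

In all cases, $\lambda$ is carried by tensors of the form $y\otimes\xi^\pm$. Projecting to the second factor gives a slice map $b\,\delta_{\xi^+}+(1-b)\delta_{\xi^-}$, where $b$ is constant by ergodicity. This map does not depend on $v$ and is not constant, contradicting Lemma 5.2. ∎

## 6. Proofs of the main theorems

**Proof of Theorem 1.5.** By Proposition 4.2, $\rho$ has a slice map. By Theorem 5.1, the map is constant. By equivariance, its value is a $\rho(\Gamma)$-invariant measure. ∎

We will use Furstenberg's lemma: a strongly irreducible unbounded subgroup of $\operatorname{SL}(V)$ preserves no probability measure on $\mathbb P(V)$ [Zi, §3.2].

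**Proof of Theorem 1.3.** Let $(C_1,\dots,C_d)$ be admissible with $\dim(C_1\cap\Lambda)>0$. Since $\Gamma C_1$ is locally finite, $\Gamma_{C_1}$ is convex cocompact with limit set $C_1\cap\Lambda$ [ELO, §3]. So this slice has dimension $\delta(\Gamma_{C_1})$. The circle $C_i$ is determined by the infinite set $f_i(C_1\cap\Lambda)$. Hence $C_1$ determines the torus, and $\rho_i(\Gamma_{C_1})$ preserves $C_i$.

If no $\varepsilon$ works, the circles $C_1$ contain an extremal sequence whose stabilizers fix points of $\mathbb P(\mathbb R^{3,1})$ through $\rho_2$. But $\rho_2$ is independent and preserves no probability measure there. This contradicts Theorem 1.5. ∎

**Proof of Theorem 1.4.** For almost every triple, $S_v\cap\Lambda$ has at least three points. Otherwise, by ergodicity, $\xi^+$ would be a function of $(\xi^-,v)$, contrary to Lemma 5.2. So $f(S_v\cap\Lambda)$ lies in a unique circle, which defines a point of $\mathbb P(\mathbb R^{3,1})$. The Dirac mass at this point is a slice map.

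By Theorem 5.1 and Furstenberg's lemma, $\rho$ is not independent. Hence $\rho$ is conjugation by a Möbius transformation $g$. Then $f=g$ on the attracting fixed points of $\Gamma$, which are dense in $\Lambda$. ∎

**Proof of Theorem 1.2.** The inequality $\delta^\infty\le\delta-1$ is the first assertion of Proposition 4.2. That subarithmetic groups give equality is proved in Section 7. So assume equality, and fix an extremal sequence $(S_j)$. We follow Margulis's deduction of arithmeticity from superrigidity.

Let $F$ be the field generated by the numbers $\operatorname{tr}\operatorname{Ad}\gamma$, where for $n=3$ we use the complex adjoint representation. Let $\mathbb F\supset F$ be the finitely generated field spanned by the matrix entries of $\Gamma$. For $n=3$ we take the entries of $\iota(\Gamma)$ and $\bar\iota(\Gamma)$.

Let $\pi$ be the standard representation of dimension $n+1$; for $n=3$ it is $\iota\otimes\bar\iota$. Each $\pi(\Gamma_{S_j})$ fixes a nonzero vector. Since this is a linear condition, the vector can be taken over $\mathbb F$. So for every embedding $\sigma$ of $\mathbb F$ in a local field, the strongly irreducible representation $\sigma\circ\pi$ satisfies the fixed point hypothesis of Theorem 1.5. Thus it is bounded or not independent. In particular it is bounded over non-archimedean fields.

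*Claim.* If $\sigma:\mathbb F\to\mathbb C$ and $\sigma(\Gamma)$ is unbounded, then $\sigma|_F$ is the identity or complex conjugation.

Let $\mathfrak l$ be the Lie algebra of the real Zariski closure of $\sigma\pi(\Gamma)$. Since $\sigma\circ\pi$ is not independent, Goursat's lemma gives a $\Gamma$-equivariant surjection $\mathfrak l\to\mathfrak g$.

If $n\ge4$, then $\mathfrak l$ is $\mathfrak{so}(n+1,\mathbb C)$ or a real form of it, so it is simple. The surjection is therefore an isomorphism. As $\mathfrak g$ is absolutely simple, $\mathfrak l$ is a real form, and $\sigma$ fixes each $\operatorname{tr}\operatorname{Ad}\gamma$.

If $n=3$, the hypothesis means that $\rho_1=\sigma\circ\iota$ is unbounded. Put $\rho_2=\sigma\circ\bar\iota$. Then $\mathfrak l$ is a subdirect product of two simple algebras, and the surjection factors through one of them. So $\rho_1$ or $\rho_2$ is projectively conjugate to $\iota$ or $\bar\iota$. If $\rho_1$ is not, then $\rho_1$ is independent and $\rho_2$ is so conjugate. In that case the slice map for $\rho_1\otimes\rho_2$ given by Proposition 4.2 contradicts Lemma 5.4. This proves the claim.

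By the claim, each $\operatorname{tr}\operatorname{Ad}\gamma$ has a bounded orbit under $\operatorname{Aut}(\mathbb C)$, so it is algebraic. Hence $F$ is a number field. By Vinberg [Vi], $\Gamma\subset\mathbf G(F)$ for an absolutely simple adjoint $F$-group $\mathbf G$ that gives $G$ at the defining place.

Every place of $F$ extends to an embedding of $\mathbb F$ in a local field. So $\Gamma$ is bounded at every other place. At the other archimedean places the traces are therefore real, and $\mathbf G$ is compact by Zariski density. At each finite place, $\Gamma$ lies in a compact open subgroup, which can be taken to be the group of integral points at almost all places. These subgroups define an arithmetic lattice $\Delta<G$ containing $\Gamma$.

Finally, $\delta(\Gamma_{S_j})>n-3$ for large $j$. So $\Gamma_{S_j}$ is Zariski dense in the stabilizer $G_{S_j}\simeq\operatorname{SO}^\circ(n-1,1)$. Its Zariski closure in $\operatorname{Res}_{F/\mathbb Q}\mathbf G$ is a $\mathbb Q$-group whose real points are, up to finite index, a compact extension of $G_{S_j}$. By the theorem of Borel and Harish-Chandra, $\Delta\cap G_{S_j}$ is a lattice in $G_{S_j}$. Thus $\Gamma$ is subarithmetic. ∎

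## 7. Extremal sequences in arithmetic groups

It remains to prove the following.

**Theorem 7.1.** *If $\delta>1$ and $\Gamma$ is subarithmetic, then $\delta^\infty(\Gamma)\ge\delta-1$.*

*Proof.* Let $\Delta\supset\Gamma$ be as in the definition. Its commensurator is dense. So there are vectors $w_j\in\mathcal V$ for which the sets $\pm\Delta w_j$ are distinct and discrete, and $\Delta_{w_j}$ is a lattice in $G_{w_j}$. By Mozes–Shah [MS] (see also [BFMS, §3]), the corresponding closed orbits equidistribute in $\Delta\backslash G$. After unfolding, this says that suitably normalized counting measures on $\Delta w_j$ converge to the invariant measure $\operatorname{vol}$ on $\mathcal V$.

**A graph of hyperspheres.** Fix a large constant $c$, and put $\mathcal S=\{\gamma\in\Gamma:L\le d(o,\gamma o)\le L+c\}$. Let $\xi_\gamma\in\mathbb S$ be the direction of $\gamma o$. By the shadow lemma, $|\mathcal S|\asymp2^{\delta L}$, and a ball of radius $r\ge2^{-L}$ contains $\xi_\gamma$ for $O(2^{\delta L}r^\delta)$ elements $\gamma\in\mathcal S$.

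Let $B=\{v\in\mathcal V:|\langle v,o\rangle|\le1\}$. Write its elements as $v=(\sqrt{1+b^2}\,\theta,b)$, with $\theta\in\mathbb S$ and $|b|\le1$. For $\gamma\in\mathcal S$, the condition $\gamma^{-1}v\in B$ confines $b$ to an interval of length $O(2^{-L})$. The length is $\asymp2^{-L}$ when $|\theta\cdot\xi_\gamma|\le\frac12$. Two such conditions also force $|\theta\cdot(\xi_\gamma-\xi_{\gamma'})|\ll2^{-L}$. Hence
$$\operatorname{vol}(B\cap\gamma B)\asymp2^{-L},\qquad\operatorname{vol}(B\cap\gamma B\cap\gamma'B)\ll\frac{2^{-2L}}{\max(|\xi_\gamma-\xi_{\gamma'}|,2^{-L})}.$$

Join $v\in B$ to $\gamma^{-1}v$ by an edge of direction $\xi_\gamma$ whenever $\gamma\in\mathcal S$ and $\gamma^{-1}v\in B$. Since $\mathcal S=\mathcal S^{-1}$, each edge has a reverse edge. Let $\deg(v)$ be the number of edges leaving $v$. Let $\deg_\kappa(v)$ be the largest number of these whose directions lie in one ball of radius $\kappa$. Summing over dyadic distances and using $\delta>1$, we obtain for $\kappa\ge2^{-L}$
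$$\int_B\deg\gg2^{(\delta-1)L},\qquad\int_B\deg_\kappa^2\ll\kappa^{\delta-1}2^{2(\delta-1)L}.$$
So we can fix small constants $\kappa,c_1>0$ such that, for all large $L$ and $q=c_12^{(\delta-1)L}$,
$$\int_B\deg>2\int_B(\deg_\kappa+q).$$
The integrands are bounded and continuous off a null set. For fixed $L$ and all large $j$, the same inequality therefore holds for sums over the finite set $B\cap\Delta w_j$.

**Pruning.** In this finite graph, repeatedly delete any vertex at which all but at most $q$ of the remaining outgoing edges have directions in one $\kappa$-ball. Deleting $v$ removes at most $2(\deg_\kappa(v)+q)$ directed edges. By the inequality above, a nonempty set $E$ survives. Each vertex of $E$ has more than $q$ edges into $E$ whose directions lie outside any prescribed $\kappa$-ball.

Fix $v\in E$. There are at least $q^r$ paths in $E$ starting at $v$, with labels $\gamma_1,\dots,\gamma_r$ satisfying $|\xi_{\gamma_{i+1}}-\xi_{\gamma_i^{-1}}|>\kappa$. For large $L$, the broken geodesic through $o,\gamma_1o,\gamma_1\gamma_2o,\dots$ stays within $O_\kappa(1)$ of the geodesic joining its endpoints. Hence each product $\gamma_1\cdots\gamma_r$ comes from at most $C^r$ paths, where $C$ does not depend on $L$.

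At least $(q/C)^r/|E|$ distinct products come from paths ending at the same vertex. They lie in one coset of $\Gamma_v$ and move $o$ by at most $r(L+c)$. Letting $r\to\infty$,
$$\delta(\Gamma_v)\ge\frac{\log(q/C)}{L+c}.$$
The right side tends to $\delta-1$ as $L\to\infty$. For each large $L$ we have found such a $v$ in $\Delta w_j$ for every large $j$. These give infinitely many $\Gamma$-orbits of hyperspheres. ∎

## References

[AV] A. Avila and M. Viana, *Extremal Lyapunov exponents: an invariance principle and applications*, Invent. Math. 181 (2010).

[BFMS] U. Bader, D. Fisher, N. Miller and M. Stover, *Arithmeticity, superrigidity, and totally geodesic submanifolds*, Ann. of Math. 193 (2021).

[BH] T. Bénard and W. He, *Multislicing and effective equidistribution for random walks on some homogeneous spaces*, preprint (2024).

[Br] M. Brin, *Topological transitivity of one class of dynamic systems and flows of frames on manifolds of negative curvature*, Funct. Anal. Appl. 9 (1975).

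[ELO] S. Edwards, M. Lee and H. Oh, *Torus counting and self-joinings of Kleinian groups*, arXiv:2210.10229.

[FS] L. Flaminio and R. Spatzier, *Geometrically finite groups, Patterson–Sullivan measures and Ratner's rigidity theorem*, Invent. Math. 99 (1990).

[Ho] M. Hochman, *On self-similar sets with overlaps and inverse theorems for entropy*, Ann. of Math. 180 (2014).

[HS] M. Hochman and P. Shmerkin, *Local entropy averages and projections of fractal measures*, Ann. of Math. 175 (2012).

[KO1] D. M. Kim and H. Oh, *Rigidity of Kleinian groups via self-joinings*, Invent. Math. 234 (2023).

[KO2] D. M. Kim and H. Oh, *Rigidity of Kleinian groups via self-joinings: measure theoretic criterion*, arXiv:2302.03552.

[Le] F. Ledrappier, *Positivity of the exponent for stationary sequences of matrices*, Lecture Notes in Math. 1186 (1986).

[LM] E. Lindenstrauss and A. Mohammadi, *Polynomial effective density in quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$*, Invent. Math. 231 (2023).

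[LO] M. Lee and H. Oh, *Properness and finiteness of totally geodesic submanifolds in the convex core*, arXiv:2511.09377.

[LY] F. Ledrappier and L.-S. Young, *The metric entropy of diffeomorphisms II*, Ann. of Math. 122 (1985).

[Ma] P. Mattila, *Geometry of sets and measures in Euclidean spaces*, Cambridge Univ. Press, 1995.

[Mi] N. Miller, *Arithmeticity, superrigidity, and totally geodesic submanifolds of infinite-volume hyperbolic manifolds*, arXiv:2610.23594.

[MM] G. Margulis and A. Mohammadi, *Arithmeticity of hyperbolic 3-manifolds containing infinitely many totally geodesic surfaces*, Ergodic Theory Dynam. Systems 42 (2022).

[MMO] C. McMullen, A. Mohammadi and H. Oh, *Geodesic planes in hyperbolic 3-manifolds*, Invent. Math. 209 (2017).

[MS] S. Mozes and N. Shah, *On the space of ergodic invariant measures of unipotent flows*, Ergodic Theory Dynam. Systems 15 (1995).

[MT] G. Margulis and G. Tomanov, *Invariant measures for actions of unipotent groups over local fields on homogeneous spaces*, Invent. Math. 116 (1994).

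[OP] J.-P. Otal and M. Peigné, *Principe variationnel et groupes kleiniens*, Duke Math. J. 125 (2004).

[Ra] M. S. Raghunathan, *A proof of Oseledec's multiplicative ergodic theorem*, Israel J. Math. 32 (1979).

[Sh] P. Shmerkin, *On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions*, Ann. of Math. 189 (2019).

[Su] D. Sullivan, *The density at infinity of a discrete group of hyperbolic motions*, Publ. Math. IHÉS 50 (1979).

[Ta] T. Tao, *Sumset and inverse sumset theory for Shannon entropy*, Combin. Probab. Comput. 19 (2010).

[Vi] È. B. Vinberg, *Rings of definition of dense subgroups of semisimple linear groups*, Math. USSR-Izv. 5 (1971).

[Wi] D. Winter, *Mixing of frame flow for rank one locally symmetric spaces and measure classification*, Israel J. Math. 210 (2015).

[Wu] M. Wu, *A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets*, Ann. of Math. 189 (2019).

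[Zi] R. Zimmer, *Ergodic theory and semisimple groups*, Birkhäuser, 1984.
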